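\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{Boundedness of the Riesz transform and rectifiability\\ in dimension or codimension at most eleven}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the conjecture of Guy David for $s$-dimensional sets in $\RR^d$ whenever $\min(s,d-s)\le 11$: if the maximal Riesz transform is finite on a set of positive and finite $H^s$ measure, then $s$ is an integer and the set is rectifiable. No lower density is assumed. In the same range we describe all non-atomic measures with $L^2$ bounded Riesz transform. The proof writes the Riesz energy as a sum of squares. We also show that the three-point identity behind it has no analogue for large $s$.
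\end{abstract}

\section{Introduction}

Let $\mu$ be a Radon measure in $\RR^d$ and let $0<s<d$. The truncated and the maximal $s$-Riesz transforms of $\mu$ are
\[
R_\eps\mu(x):=\int_{|x-y|>\eps}\frac{x-y}{|x-y|^{s+1}}\,d\mu(y),\qquad R_*\mu(x):=\sup_{\eps>0}|R_\eps\mu(x)|.
\]
We call $R_\mu$ bounded if the operators $f\mapsto R_\eps(f\mu)$ are bounded in $L^2(\mu)$ uniformly in $\eps$. For an integer $s$, a set is $s$-rectifiable if countably many $s$-dimensional $C^1$ submanifolds cover $H^s$-almost all of it.

Our main result is the following.

\begin{theorem}\label{tMain}
Let $1<s<d-1$ and $\min(s,d-s)\le 11$. Let $\mu$ be a finite Radon measure in $\RR^d$, and let $E$ be a Borel set with $\mu(E)>0$ such that
\begin{equation}\label{eqHyp}
0<\theta^{s,*}_\mu(x)<\infty\quad\mbox{and}\quad R_*\mu(x)<\infty\qquad\mbox{for all }x\in E.
\end{equation}
Then $s$ is an integer and $E$ is $s$-rectifiable.

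In particular, the same conclusion holds if $0<H^s(E)<\infty$ and, for $\mu=H^s|_E$, either $R_*\mu<\infty$ $\mu$-a.e.\ or $R_\mu$ is bounded.
\end{theorem}

Here $\theta^{s,*}_\mu(x):=\limsup_{r\to0}\Theta_\mu(x,r)$ and $\Theta_\mu(x,r):=r^{-s}\mu(B(x,r))$. We say that $\mu$ has $s$-growth if $\Theta_\mu$ is bounded. For integer $s$ we also set
\[
\beta_\mu(x,r)^2:=\inf_L\,\frac1{r^s}\int_{B(x,r)}\frac{{\rm dist}(y,L)^2}{r^2}\,d\mu(y),
\]
with the infimum over affine $s$-planes. Theorem~\ref{tMain} is deduced from a quantitative statement.

\begin{theorem}\label{tChar}
Let $s,d$ be as in Theorem~\ref{tMain} and let $\mu$ be a non-atomic Radon measure in $\RR^d$. If $s$ is not an integer, then $R_\mu$ is bounded if and only if
\begin{equation}\label{eqWolff}
\int_Q\int_0^\infty\Theta_{\mu|_Q}(x,r)^2\,\frac{dr}r\,d\mu(x)\le C\mu(Q)\quad\mbox{for all cubes }Q.
\end{equation}
If $s$ is an integer, then $R_\mu$ is bounded if and only if $\mu$ has $s$-growth and
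\begin{equation}\label{eqJones}
\int_Q\int_0^\infty\beta_{\mu|_Q}(x,r)^2\,\Theta_{\mu|_Q}(x,r)\,\frac{dr}r\,d\mu(x)\le C\mu(Q)\quad\mbox{for all cubes }Q.
\end{equation}
\end{theorem}

The question goes back to David and Semmes \cite{DS}, and the non-integer half of Theorem~\ref{tChar} is the operator form of a conjecture of Mateu, Prat and Verdera \cite{MPV}. For $s\le1$ both problems were solved by means of the curvature of measures \cite{Me,Le,Pr,MPV}. For $s\ge d-1$ they were solved by means of the maximum principle \cite{ENV2,NToV1,NToV2,JNRT,DT}. Together with these works, our theorems settle both problems for every $s$ when $d\le22$, and for every integer $s$ when $d\le 23$.

In the range $1<s<d-1$, the earlier results for general sets known to us need an additional hypothesis. Non-integer $s$ is excluded when the lower density is positive \cite{Vi,Pr}. The recent preprint \cite{Op} proves uniform rectifiability in every codimension for Ahlfors--David regular measures. Without a lower density bound, Tolsa \cite{To1} obtained rectifiability from the existence of principal values. Mayboroda and Volberg \cite{MV} obtained it from the finiteness of a square function, and they observed that David's conjecture thereby comes down to passing from the Riesz transform to the square function. Jaye, Nazarov and Tolsa \cite{JNT} later proved that a bounded square function implies \eqref{eqWolff} or \eqref{eqJones}.

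We carry out this passage. As in Melnikov's argument \cite{Me}, we symmetrize $\int|R\mu|^2d\mu$ over the three vertices of a triangle. For $s>1$ the resulting kernel changes sign \cite{Fa}. We show that for $s=11$ it is nevertheless the symmetrization of a \emph{second} positive definite kernel, and that this kernel dominates the square function. Smaller $s$ is reached by a shift of dimension, and small $d-s$ by the Fourier transform. Combining positive definiteness at one vertex with symmetry among the vertices is the idea of the three-point bounds of Bachoc and Vallentin \cite{BV}, and it is also close to the conformal bootstrap \cite{RRTV}. The shift of dimension is a device from the theory of Feynman integrals \cite{Ta}.

We do not prove the full conjecture: the range $11<s<d-11$ remains open. The number $11$ comes from an explicit polynomial, and we do not claim that it is the best the method allows. However, Section~\ref{sLimit} shows that an identity of this kind, valid in all ambient dimensions, cannot exist when $s$ is large.

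\section{$L^2$ estimates for smooth measures}

Let $\psi(x)=x\,\varphi(|x|)$ be a real Schwartz vector field, and put $\psi_t(x):=t^{-s}\psi(x/t)$. For $\rho\in C_0^\infty(\RR^d)$ let $R\rho$ be the convolution of $\rho$ with $x/|x|^{s+1}$. We write $(z)_j=z(z+1)\cdots(z+j-1)$ and $k^{\underline r}=k(k-1)\cdots(k-r+1)$.

\begin{theorem}\label{tL2}
Let $1<s<d-1$ and $\min(s,d-s)\le11$. There is $C=C(s,d,\psi)$ such that for every non-negative $\rho\in C_0^\infty(\RR^d)$
\begin{equation}\label{eqL2}
\int\int_0^\infty|\psi_t*\rho(x)|^2\,\frac{dt}t\,\rho(x)\,dx\le C\int|R\rho(x)|^2\rho(x)\,dx.
\end{equation}
\end{theorem}

We begin with the algebra. The variables $X,Y,Z$ will stand for the squared sides $|u|^2,|v|^2,|u-v|^2$ of a triangle. For $r,j\ge0$ with $m:=r+2j\in[1,5]$ let
\[
P_{r,j}:=(X+Y-Z)^r(XY)^jZ^{5-m}\bigl[(X+Y)Z-m(X-Y)^2\bigr],
\]
and define two homogeneous polynomials of degree $7$:
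\begin{align*}
P_*&:=Z^6(X+Y-Z),\\
P&:=2P_{1,0}-2P_{2,0}+10P_{3,0}+7P_{4,0}+2P_{5,0}+4P_{0,1}-14P_{2,1}-7P_{3,1}+8P_{1,2}.
\end{align*}
Note that $P_*/(XYZ)^6=2\,u\cdot v/(|u||v|)^{12}$ is twice the inner product of two Riesz kernels with $s=11$.

\begin{lemma}\label{lSym}
The sum of $P-20P_*$ over the three cyclic permutations of $(X,Y,Z)$ is zero.
\end{lemma}

\begin{proof}
Expanding, we find $P=\sum p_{ij}X^iY^jZ^{7-i-j}$, where $p_{ij}=p_{ji}$ and
\[
\begin{array}{c|rrrrrrrr}
p_{ij}&j=0&1&2&3&4&5&6&7\\ \hline
i=0&0&-9&36&-48&28&-21&24&-10\\
1&&0&5&28&-33&0&5&\\
2&&&-52&26&28&-15&&\\
3&&&&-56&20&&&
\end{array}
\]
The coefficient of $X^iY^jZ^l$ in the cyclic sum of $P$ is $p_{ij}+p_{jl}+p_{li}$. It equals $-20$ for the exponents $(0,0,7)$ and $20$ for $(0,1,6)$. It vanishes for $(0,2,5)$, $(0,3,4)$, $(1,1,5)$, $(1,2,4)$, $(1,3,3)$ and $(2,2,3)$. The cyclic sum of $20P_*$ has the same coefficients.
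\end{proof}

For a homogeneous polynomial $U$ of degree $7$, substitute $Z=X+Y-2h$ and expand in $h$:
\[
\frac{U(X,Y,Z)}{(XYZ)^6}=\sum_{k\ge0}\frac{(2h)^k}{k!}\,\Phi_k^U(X,Y).
\]
Thus $\Phi_1^{P_*}=(XY)^{-6}$, and $\Phi_k^{P_*}=0$ for $k\ne1$. The next lemma says that all the kernels $\Phi_k^P$ are positive definite. Put $z_k:=(k-1+i\tau)/2$. Expressions such as $\tau^2|\Gamma(z_1)|^2$ are extended to $\tau=0$ by continuity.

\begin{lemma}\label{lPos}
There is a polynomial $W$ such that $W(k,\tau)\ge1/5$ for all integers $k\ge0$ and all $\tau\in\RR$, and
\begin{equation}\label{eqMellin}
\Phi^P_k(X,Y)=\frac1{4\pi}\int_\RR\tau^2\,W(k,\tau)\,|\Gamma(z_k)|^2\,X^{-z_k-6}\,Y^{-\bar z_k-6}\,d\tau.
\end{equation}
\end{lemma}

\begin{proof}
Let $x=\frac12\log(X/Y)$, and let $\partial_x$ act with $XY$ and $h$ fixed. Then $\partial_xZ=X-Y$ and $\partial_x^2Z=X+Y$. Hence, with $\gamma=m-1$,
\[
\frac{P_{r,j}}{(XYZ)^6}=(2h)^r(XY)^{j-6}\Bigl(-\frac1\gamma\,\partial_x^2Z^{-\gamma}\Bigr),
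\]
where the case $\gamma=0$ is understood as a limit. For $\gamma,\nu>0$, the binomial series and Fourier inversion of the beta integral give
\[
Z^{-\gamma}=\sum_{l\ge0}\frac{(2h)^l}{l!}\,\frac{\Gamma(\gamma+l)}{\Gamma(\gamma)}\,(X+Y)^{-\gamma-l},\qquad
\frac{\Gamma(\nu)}{(X+Y)^\nu}=\frac{(XY)^{-\nu/2}}{4\pi}\int_\RR\Bigl|\Gamma\Bigl(\frac{\nu+i\tau}2\Bigr)\Bigr|^2e^{-i\tau x}\,d\tau.
\]
The operator $-\partial_x^2$ multiplies the last integrand by $\tau^2$, and after that the limit $\gamma\to0$ may be taken under the integral. For $k=r+l$ we have $(\gamma+l+i\tau)/2=z_k+j$ and $1/l!=k^{\underline r}/k!$. So \eqref{eqMellin} holds for $P_{r,j}$, with $k^{\underline r}\,|(z_k)_j|^2/(m-1)!$ in place of $W$.

Put $y=4|z_k|^2=\tau^2+(k-1)^2$, so that $4|z_k+1|^2=y+4k$. Summing the nine terms of $P$, we obtain \eqref{eqMellin} with
\[
W=2k-2k^{\underline2}+5k^{\underline3}+\tfrac76k^{\underline4}+\tfrac1{12}k^{\underline5}
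+y\Bigl(1-\tfrac7{12}k^{\underline2}-\tfrac7{96}k^{\underline3}\Bigr)+\tfrac1{48}\,k\,y\,(y+4k).
\]
Equivalently, $96W=2ky^2-b(k)y+8k\,g(k)$, where
\[
b(k)=7k^3+27k^2-42k-96,\qquad g(k)=k^4+4k^3+11k^2-100k+108.
\]
For $k=0,1,2$ the quantity $96W$ equals $96y$, $\;2y^2+104y+192$ and $4y^2+16y$, respectively. Since $y\ge(k-1)^2$, each of these is at least $20$. For $k=3+n$ with $n\ge0$, minimizing in $y$ gives $96W\ge(64k^2g-b^2)/(8k)$, and
\[
64k^2g-b^2=15n^6+148n^5+758n^4+1088n^3+927n^2+11916n+11196.
\]
Thus $96W\ge20$ in this case as well.
\end{proof}

We now turn these two lemmas into an identity. Fix a non-negative $\rho\in C_0^\infty(\RR^d)$ and a number $a$ with $1<a\le11$ and $a<d-1$. Let $f_x$ be one of the two families
\begin{equation}\label{eqFam}
f_x(u)=\rho(x-u)\qquad\mbox{or}\qquad f_x(u)=\widehat\rho(u)\,e^{2\pi ix\cdot u}.
\end{equation}
For integers $l\ge0$ and $\tau\in\RR$ define
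\[
J_l(\tau):=\int\Bigl|\int\Bigl(\frac u{|u|}\Bigr)^{\otimes l}|u|^{-a-i\tau}f_x(u)\,du\Bigr|^2\rho(x)\,dx\ \ge 0,
\]
where the norm is the Euclidean norm of a tensor. For the first family and $a=s$, the quantity $J_1(0)$ is the Riesz energy $\int|R\rho|^2\rho$.

\begin{proposition}\label{pId}
Let $\kappa=(11-a)/2$. Then
\begin{equation}\label{eqId}
J_1(0)=\sum_{l\ge0}\int_\RR w_l(\tau)\,J_l(\tau)\,d\tau,
\end{equation}
where, with a constant $c_a>0$,
\[
w_l(\tau)=c_a\,\frac{2^l}{l!}\,\Bigl|\Gamma\Bigl(\frac{l+a+i\tau}2\Bigr)\Bigr|^2\,
\sum_{n\ge0}\frac{(\kappa)_n}{n!}\,\frac{\tau^2\,W(l+2n,\tau)}{|(z_{l+2n})_6|^2}\ \ge0.
\]
\end{proposition}

\begin{proof}
Let $T(u,v):=\int f_x(u)\overline{f_x(v)}\,\rho(x)\,dx$. This function decreases rapidly on $\RR^{2d}$, and
\begin{equation}\label{eqJT}
J_l(\tau)=\iint(u\cdot v)^l\,|u|^{-l-a-i\tau}|v|^{-l-a+i\tau}\,T(u,v)\,du\,dv.
\end{equation}
For $t\in(0,\infty)^3$ put
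\[
F(t):=(t_1t_2+t_2t_3+t_3t_1)^{-\kappa}\iint e^{-t_1|u|^2-t_2|v|^2-t_3|u-v|^2}\,T(u,v)\,du\,dv.
\]
The first factor is what one would get by taking the product with a flat space of dimension $11-a$.

The function $F$ is symmetric in $t_1,t_2,t_3$. Indeed, for the first family the double integral equals
\[
\iiint e^{-t_1|x_1-x_2|^2-t_2|x_1-x_3|^2-t_3|x_2-x_3|^2}\rho(x_1)\rho(x_2)\rho(x_3)\,dx_1dx_2dx_3.
\]
For the second family $T(u,v)=\widehat\rho(u)\widehat\rho(-v)\widehat\rho(v-u)$, so it is the integral of $\prod_je^{-t_j|\xi_j|^2}\widehat\rho(\xi_j)$ over $\xi_1+\xi_2+\xi_3=0$.

For a homogeneous polynomial $U$ of degree $7$ define
\[
\cL(U):=\frac1{(5!)^3}\int_{(0,\infty)^3}(t_1t_2t_3)^5\,U(-\partial_{t_1},-\partial_{t_2},-\partial_{t_3})F(t)\,dt.
\]
We shall check that this converges absolutely. Since $F$ is symmetric, Lemma~\ref{lSym} then gives
\begin{equation}\label{eqCross}
\cL(P)=20\,\cL(P_*),
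\end{equation}
and it will remain to compute the two sides.

\smallskip\noindent\emph{Convergence.} Put $p=t_1+t_3$ and $q=t_2+t_3$, so that $t_1t_2+t_2t_3+t_3t_1=pq-t_3^2$. Then $F=\sum_{l,n\ge0}F_{l,n}$, where
\[
F_{l,n}=\frac{(\kappa)_n\,2^l}{n!\,l!}\;t_3^{\,l+2n}\,(pq)^{-n-\kappa}\iint(u\cdot v)^l\,e^{-p|u|^2-q|v|^2}\,T(u,v)\,du\,dv.
\]
Let $\lambda_1\le\lambda_2$ be the eigenvalues of $M=\left(\begin{smallmatrix}p&-t_3\\-t_3&q\end{smallmatrix}\right)$. Looking at the trace and the determinant, we see that $\lambda_2$ is comparable to the largest of the $t_j$, and $\lambda_1$ to the middle one. If $t'\in\mathbb C^3$ and $|t_j'-t_j|\le\lambda_1/10$ for all $j$, then
\[
\begin{pmatrix}{\rm Re}\,p'&-|t_3'|\\-|t_3'|&{\rm Re}\,q'\end{pmatrix}\ge\frac12M.
\]
Summing absolute values, we get
\[
\sum_{l,n}|F_{l,n}(t')|\le\frac{C}{(\lambda_1\lambda_2)^{\kappa}}\iint e^{-\frac12(p|u|^2+q|v|^2)+t_3|u\cdot v|}\,|T|\,du\,dv
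\le\frac{C\,(\lambda_1\lambda_2)^{-\kappa}}{(1+\lambda_1)^{d/2}(1+\lambda_2)^{d/2}}.
\]
In the last step we treated the two signs of $u\cdot v$ separately and diagonalized the quadratic form. By Cauchy's formula, $\sum_{l,n}|U(-\partial)F_{l,n}(t)|$ obeys the same bound multiplied by $C\lambda_1^{-7}$.

Multiply this bound by $(t_1t_2t_3)^5$ and integrate over $t_1\le t_2\le t_3$; the other orderings are identical. After the integration in $t_1$, the result is at most
\[
C\int_0^\infty\frac{t_2^{(a-3)/2}\,dt_2}{(1+t_2)^{d/2}}\int_0^\infty\frac{t_3^{(a-1)/2}\,dt_3}{(1+t_3)^{d/2}}.
\]
This is finite because $1<a<d-1$. So $\cL(U)$ converges absolutely and may be computed term by term.

\smallskip\noindent\emph{Computation.} For $X,Y>0$ and $Z=X+Y-2h>0$ we have
\[
\frac1{(5!)^3}\int(t_1t_2t_3)^5\,U(-\partial)\,e^{-pX-qY+2t_3h}\,dt=\frac{U(X,Y,Z)}{(XYZ)^6}.
\]
Differentiating in $h$ at $h=0$, we see that the same operation takes $t_3^ke^{-pX-qY}$ to $\Phi^U_k(X,Y)$. For $\nu>0$ let
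\[
I^\nu H(X,Y):=\frac1{\Gamma(\nu)^2}\int_0^\infty\!\!\int_0^\infty(\xi\eta)^{\nu-1}H(X+\xi,Y+\eta)\,d\xi\,d\eta,
\]
and let $I^0$ be the identity. The operator $I^\nu$ multiplies $e^{-pX-qY}$ by $(pq)^{-\nu}$. For ${\rm Re}\,\zeta>\nu$ it satisfies
\begin{equation}\label{eqWeyl}
I^\nu\bigl(X^{-\zeta}Y^{-\bar\zeta}\bigr)=\frac{|\Gamma(\zeta-\nu)|^2}{|\Gamma(\zeta)|^2}\,X^{\nu-\zeta}Y^{\nu-\bar\zeta}.
\end{equation}
By Fubini's theorem,
\begin{equation}\label{eqLU}
\cL(U)=\sum_{l,n\ge0}\frac{(\kappa)_n\,2^l}{n!\,l!}\iint(u\cdot v)^l\,\bigl(I^{n+\kappa}\Phi^U_{l+2n}\bigr)(|u|^2,|v|^2)\,T(u,v)\,du\,dv.
\end{equation}
To justify its use in each term, note that
\[
\int(t_1t_2t_3)^5\,\bigl|U(-\partial)\bigl(t_3^ke^{-pX-qY}\bigr)\bigr|\,dt\le C_k\,(XY)^{-6}(X+Y)^{1-k}.
\]
Let $k=l+2n$, apply $I^{n+\kappa}$ to the right-hand side, and multiply by $|u\cdot v|^l$. For $k\ge1$ the result is $O(|u|^{-a}|v|^{-a})$. For $k=0$ it is $O(|u|^{1-a}|v|^{-1-a}+|u|^{-1-a}|v|^{1-a})$, since $\kappa<5$. Both are integrable against $|T|$.

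For $U=P_*$ only the term $(l,n)=(1,0)$ of \eqref{eqLU} survives, and \eqref{eqWeyl} gives
\[
\cL(P_*)=2\,\Gamma\bigl(\tfrac{a+1}2\bigr)^2\,(5!)^{-2}\,J_1(0).
\]
For $U=P$ we insert \eqref{eqMellin} and apply \eqref{eqWeyl} with $\zeta=z_{l+2n}+6$ and $\nu=n+\kappa$. Then $\zeta-\nu=(l+a+i\tau)/2$. By \eqref{eqJT}, the double integral in \eqref{eqLU} equals
\[
\frac1{4\pi}\int_\RR\frac{\tau^2\,W(l+2n,\tau)}{|(z_{l+2n})_6|^2}\,\Bigl|\Gamma\Bigl(\frac{l+a+i\tau}2\Bigr)\Bigr|^2J_l(\tau)\,d\tau.
\]
All these terms are non-negative, and \eqref{eqCross} becomes \eqref{eqId}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tL2}]
We first show that, in the setting of Proposition~\ref{pId},
\begin{equation}\label{eqPoly}
\int_\RR(1+|\tau|)^{-N}J_1(\tau)\,d\tau\le C\,J_1(0)
\end{equation}
for some $N$ and $C$ depending only on $a$ and $d$.

Let $l$ be odd, let $\sigma$ be the uniform probability measure on $S^{d-1}$, and let $e$ be a unit vector. The kernel $(\omega\cdot\omega')^l$ on $S^{d-1}$ is positive definite and rotation invariant. Its eigenvalue on linear functions is $\alpha_l=\int(\omega\cdot e)^{l+1}d\sigma(\omega)\ge c\,l^{-(d-1)/2}$. The kernel $\omega\cdot\omega'$ has eigenvalue $1/d$ on linear functions and annihilates the other spherical harmonics. Hence $J_l\ge d\,\alpha_lJ_1$. Keeping only the terms $n=0$ in \eqref{eqId} and using $W\ge1/5$, we obtain
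\[
J_1(0)\ge c\int_\RR J_1(\tau)\sum_{l\ {\rm odd}}l^{-(d-1)/2}\,\frac{2^l}{l!}\,\frac{\tau^2\,|\Gamma(\frac{l+a+i\tau}2)|^2}{|(z_l)_6|^2}\,d\tau.
\]
For $|\tau|\le1$ the term $l=1$ is bounded below, because $z_1=i\tau/2$. For $|\tau|>1$ take an odd $l\in[\tau^2,\tau^2+2]$. The product formula
\[
|\Gamma(x+iy)|^2=\Gamma(x)^2\prod_{j\ge0}\Bigl(1+\frac{y^2}{(x+j)^2}\Bigr)^{-1}
\]
and Stirling's formula give $\frac{2^l}{l!}|\Gamma(\frac{l+a+i\tau}2)|^2\ge c\,l^{a-3/2}$, while $|(z_l)_6|^2\le Cl^{12}$. This proves \eqref{eqPoly}.

Next let $\chi(u)=u\,\phi(|u|)$ be a Schwartz vector field, and put $H(r)=r^{a+1}\phi(r)$. Then $H$ is a Schwartz function of $\log r$. Hence $H(r)=\frac1{2\pi}\int\widetilde H(\tau)r^{-i\tau}d\tau$ with $\widetilde H$ rapidly decreasing. Since $t^{-a}\chi(u/t)=u\,|u|^{-a-1}H(|u|/t)$, Plancherel's theorem in the variable $\log t$ and \eqref{eqPoly} yield
\begin{equation}\label{eqPl}
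\int\int_0^\infty\Bigl|\int t^{-a}\chi(u/t)f_x(u)\,du\Bigr|^2\frac{dt}t\,\rho(x)\,dx
=\frac1{2\pi}\int_\RR|\widetilde H(\tau)|^2J_1(\tau)\,d\tau\le C\,J_1(0).
\end{equation}

If $s\le11$, take $a=s$, $\chi=\psi$ and the first family in \eqref{eqFam}. Then \eqref{eqPl} is \eqref{eqL2}.

If $d-s\le11$, take $a=d-s$, which again lies in $(1,d-1)$, and the second family. The Fourier transform of $x/|x|^{s+1}$ is a non-zero multiple of $u/|u|^{a+1}$. So $J_1(0)$ is a constant multiple of $\int|R\rho|^2\rho$. Moreover, $\chi=\widehat\psi$ has the required form, and $\psi_t*\rho(x)=\int t^a\chi(tu)f_x(u)\,du$. After the substitution $t\mapsto1/t$, \eqref{eqPl} is again \eqref{eqL2}.
\end{proof}

\section{From $E$ to the square function}

Fix a non-increasing $\varphi\in C^\infty([0,\infty))$ which equals $1$ on $[0,1]$ and is supported in $[0,2)$. With $\psi(x)=x\,\varphi(|x|)$, put
\[
S_\mu f(x):=\Bigl(\int_0^\infty|\psi_t*(f\mu)(x)|^2\,\frac{dt}t\Bigr)^{1/2}.
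\]
We use the following published results.

\begin{itemize}
\item[(A)] If $\mu$ is non-atomic and $R_\mu$ is bounded, then $\mu$ has $s$-growth \cite[Part III, Proposition 1.4]{Da}.

\item[(B)] If $\mu$ has $s$-growth and $\int_Q\int_0^{\ell(Q)}|\psi_t*\mu|^2\frac{dt}t\,d\mu\le C\mu(3Q)$ for all cubes $Q$, then $S_\mu$ is bounded in $L^2(\mu)$. This is the $T1$ theorem of \cite{MM}.

\item[(C)] Let $\mu$ be non-atomic and let $S_\mu$ be bounded in $L^2(\mu)$. Then \eqref{eqWolff} holds if $s$ is not an integer, and \eqref{eqJones} holds if it is \cite{JNT}.

\item[(D)] Condition \eqref{eqWolff} implies that $R_\mu$ is bounded \cite{MPV,ENV1}. For integer $s$, so does \eqref{eqJones} together with $s$-growth \cite{Gi}.

\item[(E)] Let $\mu$ be finite, and let $\theta^{s,*}_\mu<\infty$ and $R_*\mu<\infty$ on a Borel set $E$ with $\mu(E)>0$. Then there is a compact $E'\subset E$ with $\mu(E')>0$ such that $\mu|_{E'}$ has $s$-growth and $R_{\mu|_{E'}}$ is bounded. This is the theorem of Nazarov, Treil and Volberg \cite{NTrV}; see also \cite{Vo,To2}.

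\item[(F)] Let $s$ be an integer, and let $\nu$ be compactly supported, with $s$-growth and $\iint_0^\infty\beta_\nu^2\,\Theta_\nu\,\frac{dr}r\,d\nu<\infty$. Then $\nu$ has the corona decomposition of Azzam and Tolsa \cite{AT}; see also \cite{Gi}. That is, the cubes of a David--Mattila lattice for $\nu$ are partitioned into trees with the following properties, where $\Theta(Q)$ denotes the density of $\nu$ in the ball attached to $Q$.
\begin{itemize}
\item The top cubes $Q$ satisfy $\sum_Q\Theta(Q)^2\nu(Q)<\infty$.
\item If $x$ lies in a cube $Q'$ of the tree with top $Q$, then $\Theta_\nu(x,r)\le C\Theta(Q)$ for $r$ in a fixed range comparable to $\ell(Q')$, and these ranges cover all small scales.
\item Up to a $\nu$-null set, the points of a top cube which lie in no smaller top cube belong to a Lipschitz image of $\RR^s$.
\end{itemize}
\end{itemize}

The step that was missing is the following.

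\begin{proposition}\label{pRS}
Let $s,d$ be as in Theorem~\ref{tMain}. If $\mu$ is non-atomic and $R_\mu$ is bounded, then $S_\mu$ is bounded in $L^2(\mu)$.
\end{proposition}

\begin{proof}
By (A), $\mu$ has $s$-growth. Fix a cube $Q$ and put $\nu=\mu|_{3Q}$. Let $\rho_\eps=\nu*\eta_\eps$, where $\eta_\eps\ge0$ is a standard mollifier supported in $B(0,\eps)$, and let $K(x)=x/|x|^{s+1}$.

We have $|K*\eta_\eps|\le C\eps^{-s}$. If $|x-y|\le\eps$ and $|y-z|>4\eps$, then also
\[
|K*\eta_\eps(x-z)-K(y-z)|\le C\eps\,|y-z|^{-s-1}.
\]
The growth condition therefore gives $|R\rho_\eps(x)-R_{4\eps}\nu(y)|\le C$ whenever $|x-y|\le\eps$. Consequently
\[
\int|R\rho_\eps|^2\rho_\eps\,dx\le2\int|R_{4\eps}\nu|^2d\nu+C\mu(3Q)\le C\mu(3Q).
\]
For each $t>0$ the integral $\int|\psi_t*\rho_\eps|^2\rho_\eps\,dx$ tends to $\int|\psi_t*\nu|^2d\nu$ as $\eps\to0$. By Theorem~\ref{tL2} and Fatou's lemma,
\[
\int\int_0^\infty|\psi_t*\nu|^2\,\frac{dt}t\,d\nu\le C\mu(3Q).
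\]
For $t\le\ell(Q)/2$ we have $\psi_t*\mu=\psi_t*\nu$ on $Q$. For the remaining $t\le\ell(Q)$ we use the bound $|\psi_t*\mu|\le C$. This verifies the hypothesis of (B).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tChar}]
Necessity follows from (A), Proposition~\ref{pRS} and (C). Sufficiency is (D).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tMain}]
Take $E'\subset E$ as in (E) and put $\nu=\mu|_{E'}$. This measure is non-atomic, and $\theta^{s,*}_\nu>0$ $\nu$-a.e.\ by the Lebesgue--Besicovitch differentiation theorem. We apply Theorem~\ref{tChar} to $\nu$, with a cube containing $E'$.

If $s$ were not an integer, then $\int_0^\infty\Theta_\nu(x,r)^2\frac{dr}r$ would be finite $\nu$-a.e. This would force $\theta^{s,*}_\nu=0$ $\nu$-a.e., which is impossible. So $s$ is an integer, and (F) applies to $\nu$.

For $\nu$-a.e.\ $x$, the sum of $\Theta(Q)^2$ over the top cubes $Q$ containing $x$ is finite. If there were infinitely many such cubes, their densities would tend to zero, and we would get $\theta^{s,*}_\nu(x)=0$. Hence $\nu$-a.e.\ point lies in a smallest top cube. So $\nu$ is carried by countably many Lipschitz images of $\RR^s$.

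The same argument applies to every Borel subset of $E$ of positive $\mu$-measure. By exhaustion, countably many Lipschitz images of $\RR^s$ cover $\mu$-almost all of $E$. Since $\theta^{s,*}_\mu>0$ on $E$, every $\mu$-null subset of $E$ is $H^s$-null. Thus $E$ is $s$-rectifiable.

Finally, let $\mu=H^s|_E$ with $0<H^s(E)<\infty$. The density condition in \eqref{eqHyp} then holds $\mu$-a.e., which settles the case $R_*\mu<\infty$. If instead $R_\mu$ is bounded, the argument above applies to every compact $E'\subset E$ of positive measure, without recourse to (E).
\end{proof}

\section{Large dimensions}\label{sLimit}

At a vertex of a triangle with adjacent sides $u,v$, let $\theta$ be the angle and let $x=\log(|u|/|v|)$. Consider kernels of the form
\begin{equation}\label{eqClass}
\Phi(u,v)=(|u||v|)^{-s}\sum_{k\ge0}\cos^k\theta\int_\RR w_k(\tau)\cos(\tau x)\,d\tau,
\end{equation}
where $w_k\ge0$ and $\sum_kr^k\|w_k\|_1<\infty$ for every $r<1$. The terms of this series are positive definite in every ambient dimension. Lemmas~\ref{lSym} and~\ref{lPos} say that for $s=11$ one such kernel has the same sum over the three vertices as $u\cdot v/(|u||v|)^{s+1}$.

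\begin{proposition}\label{pLimit}
If $s$ is sufficiently large, then no kernel \eqref{eqClass} has the same sum over the vertices as $u\cdot v/(|u||v|)^{s+1}$ on all non-degenerate triangles.
\end{proposition}

\begin{proof}
Normalize triangles to have area $1/2$, so that $|u||v|=1/\sin\theta$. For a finite signed measure $\nu$ carried by a compact set of triangles, put
\[
M_k(\tau):=\int\sum_{\rm vertices}\sin^s\theta\,\cos^k\theta\,\cos(\tau x)\,d\nu.
\]
The identity in question would give $M_1(0)=\sum_k\int w_kM_k\,d\tau$. We construct $\nu$ with $M_1(0)=0$ and $M_k(\tau)>0$ for all $(k,\tau)\ne(1,0)$. Then every $w_k$ must vanish. This is absurd, since the Riesz sum is positive on an equilateral triangle.

Fix a smooth even probability density $\omega$ supported in $|x|\le1/100$, with $\widehat\omega(\tau):=\int\omega(x)\cos(\tau x)\,dx\ge0$. Put
\[
L=4(\|\omega''\|_1+1)\Bigl(\frac{\sin46^\circ}{\sin44^\circ}\Bigr)^s,\qquad\delta=L\sin^s68^\circ,\qquad\eta=s^{-1/2}.
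\]
Since $\sin46^\circ\sin68^\circ/\sin44^\circ<0.97$, the number $\delta$ is exponentially small in $s$.

Let $\Delta^\pm(x)$ be the triangle having a vertex with $\cos\theta=\pm\eta$ and with the given value of $x$. For large $s$ and $|x|\le 1/100$, its other two angles lie between $44^\circ$ and $46^\circ$. For $0\le\eps\le1$ let $\nu$ consist of three parts:
\begin{itemize}
\item the density $\pm(-\omega''-\eps\omega)(x)\,dx$ on the triangles $\Delta^\pm(x)$;
\item the mass $L$ on the triangle with angles $44^\circ,68^\circ,68^\circ$;
\item the mass $\delta/\sin^s60^\circ$ on the equilateral triangle.
\end{itemize}
Separating the distinguished vertices of $\Delta^\pm(x)$, we can write
\[
M_k(\tau)=(1-\eta^2)^{s/2}\bigl(\eta^k-(-\eta)^k\bigr)(\tau^2-\eps)\,\widehat\omega(\tau)+E_k(\tau).
\]

We estimate $E_k$. The $44^\circ$ vertex has $x=0$, so it contributes $4(\|\omega''\|_1+1)\sin^s46^\circ\cos^k44^\circ$. This dominates the contribution of the remaining vertices of $\Delta^\pm(x)$. The equilateral triangle contributes $3\delta\,2^{-k}$, and the two $68^\circ$ vertices contribute at least $-2\delta\,2^{-k}$. Hence $E_k\ge\delta\,2^{-k}$. Also, $E_1$ is even and $|E_1|+|E_1''|\le C\delta$.

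Put $b=2\eta(1-\eta^2)^{s/2}$, so that $b\ge\eta$ for large $s$. The value $M_1(0)$ is positive for $\eps=0$ and negative for $\eps=1$. Choose $\eps$ so that it vanishes; then $b\eps=E_1(0)\le C\delta$. It remains to check the signs.

For even $k$ we have $M_k=E_k>0$. For odd $k\ge3$ we have $M_k\ge\delta\,2^{-k}-C\delta\eta^{k-1}>0$. For $k=1$ and $\tau^2\ge\eps$ we have $M_1\ge E_1>0$. Finally, for $0<\tau^2<\eps$,
\[
M_1(\tau)=b\bigl[\tau^2\widehat\omega(\tau)+\eps(1-\widehat\omega(\tau))\bigr]+E_1(\tau)-E_1(0)\ge\Bigl(\frac\eta2-C\delta\Bigr)\tau^2>0.\qedhere
\]
\end{proof}

The signed measure in this proof does not come from a set in $\RR^d$, so Proposition~\ref{pLimit} is not evidence against David's conjecture. It shows that a proof covering all dimensions needs more than a kernel of the form \eqref{eqClass}.

\end{document}
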